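\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amssymb}

\newtheorem{introtheorem}{Theorem}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

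\title[Ax--Schanuel for Mumford curves]{Ax--Schanuel for Mumford curves in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent The Ax--Schanuel theorem for a hyperbolic Riemann surface says that every unexpected algebraic relation among the arguments, values and derivatives of an automorphic function comes from a commensurability of the uniformizing group.

We prove the corresponding theorem, derivatives included, for products of arbitrary Mumford curves over a nonarchimedean field of any characteristic. In characteristic $p$ the only new exceptions are Frobenius twists. It follows that the nonarchimedean Ax--Lindemann theorem of Chambert-Loir and Loeser extends to positive characteristic, with no arithmetic hypothesis on the Schottky groups.

The proof combines a general theorem of Ax--Schanuel type for formal leaves of principal bundles, valid in every characteristic, with a rigidity statement obtained from cross-ratios with points of the limit set.
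\end{abstract}

\maketitle

\section*{Introduction}

Let $j$ be a nonconstant automorphic function for a Fuchsian group $\Gamma$ of finite covolume. Let $t_1,\dots,t_n$ be the coordinates on an irreducible $d$-dimensional analytic germ in a power of the upper half plane. The Ax--Schanuel theorem states that the $4n$ functions
$$t_i,\quad j(t_i),\quad j'(t_i),\quad j''(t_i)$$
generate a field of transcendence degree at least $3n+d$, unless some $t_i$ is constant, or two of them differ by an element of the commensurator of $\Gamma$. The model is Ax's theorem on the exponential function \cite{Ax1}, \cite{Ax2}. The statement is due to Pila and Tsimerman \cite{PT} for the modular group. Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN} obtained results of this kind for general Fuchsian groups from a theorem on principal connections; see also \cite{CFN}.

Over a nonarchimedean field, the role of hyperbolic Riemann surfaces is played by Mumford curves, which are uniformized by Schottky groups (\cite{Mumford}, \cite{GvdP}). Chambert-Loir and Loeser \cite{CLL} proved the Ax--Lindemann theorem for products of such curves. This is the part of the statement that concerns algebraic germs and involves no derivatives. They work over a finite extension of $\Q_p$, and they assume that the Schottky groups are defined over a number field, so that rational points can be counted. The differential method of \cite{BCFN} needs no assumption of the second kind, but it is confined to characteristic zero. In positive characteristic, Kowalski \cite{Kowalski} proved an analogue of Ax's theorem for commutative groups, under an additional hypothesis on the formal maps involved.

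In this paper we settle the Ax--Schanuel problem for all Mumford curves in positive characteristic.

\subsection*{Example}
Let $K$ be a complete algebraically closed nonarchimedean field of characteristic $p$. Let $\Gamma\subset\PGL(2,K)$ be any Schottky group of rank at least two, and let $f$ be a $\Gamma$-invariant meromorphic function on its domain of discontinuity, with $f'\neq0$. Are the functions
$$f(z),\quad f(z+z^p),\quad f(z+z^{p^2}),\quad\dots$$
algebraically independent? Ordinary differentiation treats them as translates of $f$ by constants. Counting points of bounded height is not available in the usual form, since the entries of $\Gamma$ need not lie in a global field. It follows from Theorem \ref{mainthm} that these functions, together with their first derivatives, are algebraically independent over $K(z)$.

\medskip

We now fix the setting. Let $K$ be algebraically closed and complete for a nontrivial nonarchimedean absolute value. For $i=1,\dots,n$, let $\Gamma_i\subset\PGL(2,K)$ be a Schottky group of rank at least two, with limit set $\Lambda_i$, domain of discontinuity $\Omega_i=\PP^{1,\an}-\Lambda_i$, and Mumford curve $X_i=\Gamma_i\backslash\Omega_i$. Write
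$$\pi\colon\Omega=\prod_{i=1}^n\Omega_i\longrightarrow X^{\an},\qquad X=\prod_{i=1}^n X_i,$$
for the uniformization map. The letter $q$ always denotes a power $p^e$, $e\geq0$, of the characteristic $p$ of $K$; in characteristic zero it denotes $1$. For $g\in\PGL(2,K)$, we let $g^{(q)}$ be the result of raising all entries of $g$ to the power $q$, so that $(gz)^q=g^{(q)}z^q$.

The literal analogue of the complex statement is false in characteristic $p$. Indeed, if $\Gamma_2=\Gamma_1^{(p)}$, then $\pi$ maps the curve $z_2=z_1^p$ onto the graph of the relative Frobenius of $X_1$, although $z_1$ and $z_2$ are not related by a M\"obius transformation. We therefore call an equation
$$z_j=a\cdot z_i^{\,q}\qquad(i\neq j,\ a\in\PGL(2,K))$$
a \emph{special relation} if $a\Gamma_i^{(q)}a^{-1}$ is commensurable with $\Gamma_j$. A subvariety $Z\subseteq(\PP^1)^n$ is \emph{weakly special} if there is a subset $S\subseteq\{1,\dots,n\}$ such that $Z$ is defined by one equation for each $j\notin S$. This equation is either $z_j=c_j$ with $c_j\in\Omega_j(K)$, or a special relation $z_j=a_j\cdot z_{i(j)}^{\,q_j}$ with $i(j)\in S$.

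A second adjustment is needed because $f''=0$ in characteristic two. We use instead the Hasse derivative $f^{[2]}$, defined by
$$f(z+\varepsilon)=f(z)+f'(z)\varepsilon+f^{[2]}(z)\varepsilon^2+\cdots.$$
Finally, a \emph{formal germ} at a $K$-point of a variety or analytic space is a formal subscheme $\cU=\Spf B$, where $B$ is the quotient of the completed local ring by a prime ideal. Its dimension is the Krull dimension of $B$. Our result is as follows.

\begin{introtheorem}\label{mainthm}
Let $K$ have arbitrary characteristic, and let $\Gamma_1,\dots,\Gamma_n\subset\PGL(2,K)$ be arbitrary Schottky groups of rank at least two.
\begin{itemize}
\item[\textup{(i)}] Let $f_i$ be a $\Gamma_i$-invariant meromorphic function on $\Omega_i$ with $f_i'\neq0$. Let $\cU$ be a formal germ in $\Omega$, with coordinate functions $t_1,\dots,t_n$. Suppose that no $t_i$ is constant and that no special relation holds on $\cU$. Then
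$$\trdeg_K K\bigl(t_i,\ f_i(t_i),\ f_i'(t_i),\ f_i^{[2]}(t_i)\ :\ 1\leq i\leq n\bigr)\ \geq\ 3n+\dim\cU.$$
In particular, $\trdeg_K K\bigl(t_i,f_i(t_i):1\leq i\leq n\bigr)\geq n+\dim\cU$.
\item[\textup{(ii)}] Let $Y\subseteq(\PP^1)^n$ be an irreducible subvariety with a $K$-point in $\Omega$. Then the Zariski closure of $\pi(Y\cap\Omega)$ equals $\pi(Z\cap\Omega)$ for a weakly special $Z\supseteq Y$. In particular, if $V\subseteq X$ is a closed subvariety and $Y$ is maximal with $\pi(Y\cap\Omega)\subseteq V$, then $Y$ is weakly special.
\end{itemize}
\end{introtheorem}

The germ $\cU$ need not converge, and no separability is required of it. The proof is the same in all characteristics. In characteristic zero, however, its first half amounts to the method of \cite{BCFN}; the new content is in characteristic $p$.

The starting point is an idea of Ax \cite{Ax2}, developed for principal bundles in \cite{BCFN}. On the Zariski closure of a piece of leaf, the image of the connection form is a first integral. It is therefore constant, and hence a Lie subalgebra. In characteristic $p$ this first order information does not suffice, since $p$-th powers have differential zero and Lie subalgebras do not determine subgroups. We apply the same idea to the entire formal image of the horizontal trivialization. Its dimension is controlled by a formal version of Remmert's rank theorem, which needs no generic smoothness. The outcome, Theorem \ref{formal}, holds for every algebraic group, and has nothing to do with uniformization.

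The paper is organized as follows. Section \ref{leaves} contains this general theorem. In Section \ref{curves} we construct the principal bundle to which it will be applied, and we prove that a nonconstant map to a Mumford curve is determined by its monodromy. Section \ref{proof} contains the proof of Theorem \ref{mainthm}.

\section{Formal leaves and formal subgroups}\label{leaves}

In this section $K$ is any uncountable algebraically closed field, varieties are integral, and $G$ is a connected smooth algebraic group over $K$. We write $\widehat G=\Spf A$ for its completion at the identity, and $\m$ for the maximal ideal of $A$. The letter $T$ denotes a local Artinian $K$-algebra with residue field $K$. A \emph{formal subgroup} of $G$ is a closed formal subscheme $\cH\subseteq\widehat G$ such that every $\cH(T)$ is a subgroup of $\widehat G(T)$.

\subsection*{Cocycles}
For a variety $W$ and $k\geq1$, let $W^{(k)}\subseteq W\times W$ be defined by the $k$-th power of the ideal of the diagonal. Let $\cP_k$ be its structure sheaf, regarded as a coherent $\OO_W$-module through the first projection. The fibre of $\cP_k$ at $w\in W(K)$ is $\OO_{W,w}/\m_w^k$, and $\cP_k$ is locally free on the smooth locus of $W$.

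\begin{definition}
A \emph{cocycle} on $W$ with values in $G$ is a compatible system of morphisms $\phi\colon W^{(k)}\to G$ such that
$$\phi(w,w)=1,\qquad \phi(w,w')\,\phi(w',w'')=\phi(w,w'')$$
for all points $w,w',w''$ with values in a $K$-algebra that are congruent modulo a nilpotent ideal. For $w\in W(K)$ we put
$$\phi_w=\phi(w,\cdot)\colon\widehat W_w\to\widehat G,$$
and we call the formal scheme $\cL_w=\phi_w^{-1}(1)$ the \emph{leaf} at $w$.
\end{definition}

The basic example is the total space of a principal $G$-bundle with a stratification, that is, with parallel transport between infinitesimally near fibres. There $\phi(w,w')$ is the element of $G$ that carries the parallel transport of $w$ to $w'$. Cocycles can be restricted to subvarieties.

A cocycle induces homomorphisms of $\OO_W$-algebras
$$\phi_k^*\colon\OO_W\otimes_K A/\m^k\longrightarrow\cP_k.$$
We write $\m\cP_k$ for the ideal generated by the image of $\m$. We say that $\phi$ \emph{takes values in} $\Spf A/I$ on an open subset of $W$ if every $\phi_k^*$ annihilates $I$ there.

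\subsection*{The formal subgroup of a dense leaf}

\begin{theorem}\label{formal}
Let $\phi$ be a cocycle on a variety $W$. Let $\cU$ be a formal germ at a point $w_0\in W(K)$ that is contained in $\cL_{w_0}$ and is Zariski dense in $W$. Then there is a formal subgroup $\cH=\Spf A/I$ of $G$, with $I$ prime, such that
$$\dim\cH\leq\dim W-\dim\cU$$
and $\phi$ takes values in $\cH$ on the smooth locus of $W$.
\end{theorem}

\begin{proof}
Put $m=\dim W$. For a field $E\supseteq K(W)$, consider the complete Noetherian local ring
$$L_E=\varprojlim_k\ E\otimes_{\OO_W}(\cP_k/\m\cP_k).$$
It is the ring of the leaf at the generic point, after extension of scalars to $E$. Its Hilbert function does not depend on $E$, and hence neither does its dimension, which we call $d$.

\smallskip
\emph{Step 1: comparison of $\cU$ with the generic leaf.} We claim:
\begin{enumerate}
\item[(a)] $d\geq\dim\cU$;
\item[(b)] if $c\in K(W)$ and $1\otimes c-c\otimes1$ vanishes in $L_{K(W)}$, then $c\in K$.
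\end{enumerate}
Write $\cU=\Spf B$ and $E=\Frac B$. By Zariski density, $E$ contains $K(W)$. Since $K$ is algebraically closed, $B_2=B\hot_K B$ is a complete local domain of dimension $2\dim B$ (\cite{Nagata}, \S47). The kernel $J$ of the multiplication map $B_2\to B$ is therefore a prime of height $\dim B$. The completion of $(B_2)_J$ is
$$Q=\varprojlim_k\ E\otimes_B B_2/J^k.$$
It has dimension $\dim B$, and it contains $B_2$.

The $B$-algebra $B_2/J^k$ is generated by the elements $1\otimes y-y\otimes1$, where $y$ runs through a system of affine coordinates of $W$ near $w_0$. So the natural map $B\otimes_{\OO_W}\cP_k\to B_2/J^k$ is surjective. It annihilates $\m$, because
$$\phi(u,u')=\phi(w_0,u)^{-1}\phi(w_0,u')=1\qquad\text{for all }u,u'\in\cU(T).$$
Thus $Q$ is a quotient of $L_E$, and (a) follows. For (b), write $c=b_1/b_2$ with $b_1,b_2\in B$. Then $b_1\otimes b_2=b_2\otimes b_1$ in $Q$, hence in $B_2$, and hence in $B\otimes_KB$. This means that $b_1$ and $b_2$ are linearly dependent over $K$.

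\smallskip
\emph{Step 2: the formal image at a very general point.} For $l\geq k$, let $\cI_{k,l}$ be the image of $\ker\phi_l^*$ in $\OO_W\otimes A/\m^k$. Call a smooth point $w\in W(K)$ \emph{very general} if all the coherent sheaves
$$\operatorname{coker}\phi_l^*,\qquad(\OO_W\otimes A/\m^k)/\cI_{k,l},\qquad\cP_l/\m\cP_l$$
are free at $w$. These are countably many dense open conditions, and $K$ is uncountable, so the very general points are Zariski dense.

At such a point, $\ker\phi_l^*$ and $\cI_{k,l}$ are direct summands, and their formation commutes with every base change from $\OO_{W,w}$. For fixed $k$, the generic fibres of the $\cI_{k,l}$ form a decreasing sequence, which is eventually constant. Its final value defines a rational map $c_k$ from $W$ to a Grassmannian of subspaces of $A/\m^k$. This map is regular at every very general point, and it is given there by $\cI_{k,l}$ for all large $l$.

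Fix a very general $w$, and put
$$R=\widehat\OO_{W,w},\qquad I=\ker(\phi_w^*\colon A\to R).$$
The ideal $I$ is prime. It is the inverse limit of the finite-dimensional spaces $\ker(A/\m^l\to R/\m_R^l)$. By the Mittag-Leffler property, its image in $A/\m^k$ is therefore $c_k(w)$.

Let $w'\in\widehat W_w(T)$, $h=\phi(w,w')$ and $F\in I$. Denote by $F_h\in T\otimes A$ the function $g\mapsto F(hg)$. Then
\begin{equation}\label{translate}
F_h\bmod\m^k\ \in\ c_k(w')\subseteq T\otimes A/\m^k.
\end{equation}
To see this, base change $\phi_l^*$ along $w'$, and let $w''$ be the point of $\widehat W_w$ with values in $T\otimes_{\OO_W}\cP_l$ that is given by the second projection. The image of $F_h$ is
$$F\bigl(\phi(w,w')\phi(w',w'')\bigr)=F\bigl(\phi(w,w'')\bigr)=0.$$
This holds for every $l$, and \eqref{translate} follows from the compatibility with base change.

\smallskip
\emph{Step 3: the maps $c_k$ are constant.} If $w'\in\cL_w(T)$, then $h=1$, and \eqref{translate} gives $T\otimes c_k(w)\subseteq c_k(w')$. Both sides are direct summands of the same rank, so they are equal. Hence $c_k$ is constant on the formal scheme $\cL_w$.

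Let $c\in K(W)$ be a quotient of two Pl\"ucker coordinates of $c_k$. We have shown that $c-c(w)\in\m R$ at every very general $w$ where the denominator does not vanish. Thus, for each $l$, the section $1\otimes c-c\otimes1$ of $\cP_l/\m\cP_l$ vanishes at a dense set of points. It therefore vanishes at the generic point. By (b), $c\in K$.

So $c_k$ is constant, with value $(I+\m^k)/\m^k$. Since $\cI_{k,l}\subseteq\ker\phi_k^*$, the map $\phi_k^*$ annihilates $I$ at the generic point. It then does so on the whole smooth locus, where $\cP_k$ is locally free. In other words, $\phi$ takes values in $\cH=\Spf A/I$ there.

\smallskip
\emph{Step 4: $\cH$ is a subgroup.} We can now read \eqref{translate} as
$$F_h\in T\otimes(I+\m^k)\qquad\text{for all }F\in I,\text{ all }k,\text{ and all }w'\in\widehat W_w(T).$$
So the comultiplication of $F$ has image zero in $R\hot A/I$. As $A/I\to R$ is injective, it already has image zero in $A/I\hot A/I$. Thus $\cH$ is closed under multiplication. For $h\in\cH(T)$, left translation by $h$ induces a surjective endomorphism of the Noetherian ring $T\otimes A/I$. This must be an automorphism, whence $h^{-1}\in\cH(T)$.

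\smallskip
\emph{Step 5: the dimension of $\cH$.} Since $w$ is very general, $R/\m R$ has the same Hilbert function as $L_{K(W)}$, so it has dimension $d$. By prime avoidance, choose $y_1,\dots,y_d\in\m_R$ that form a system of parameters of $R/\m R$ and part of a system of parameters of $R$. The ring
$$R'=R/(y_1,\dots,y_d)$$
has dimension $m-d$. It is finite over $A$, because $R'/\m R'$ is Artinian and both rings are complete.

Consider $D=R\hot_AR$. It represents the pairs $(w',w'')$ of points of $\widehat W_w$ with $\phi_w(w')=\phi_w(w'')$, or equivalently with $\phi(w',w'')=1$. If $\mathfrak j$ is the kernel of the multiplication map $D\to R$, this description gives
$$D/\mathfrak j^k=R\otimes_{\OO_W}(\cP_k/\m\cP_k).$$
The completion of $D_{\mathfrak j}$ is therefore $L_{\Frac R}$. So $\mathfrak j$ has height $d$, and $\dim D\geq m+d$.

The ring $D'=R\otimes_AR'$ is the quotient of $D$ by $d$ elements of its maximal ideal, so $\dim D'\geq m$. It is also finite over the $m$-dimensional domain $R$. It follows that $R\to D'$ is injective. Hence every element of $A$ that vanishes in $R'$ also vanishes in $R$. Consequently $A/I$ is a quotient of the image of $A$ in $R'$. Since $R'$ is finite over that image, (a) gives
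$$\dim\cH\leq\dim R'=m-d\leq\dim W-\dim\cU.\qedhere$$
\end{proof}

\subsection*{From formal to algebraic subgroups}
If $\cH=\Spf A/I$ is a formal subgroup with $I$ prime, then its Zariski closure $N$ is a connected smooth algebraic subgroup of $G$, because $\cH\times\cH$ is Zariski dense in $N\times N$. The next statement is a formal counterpart of Chevalley's theorem that, in characteristic zero, a linear Lie algebra and its algebraic hull have the same derived algebra. Results of this type for formal groups go back to Dieudonn\'e; we include a proof.

\begin{proposition}\label{sparse}
Suppose that $G$ is affine and equal to its commutator subgroup. Then the only Zariski dense formal subgroup of $G$ is $\widehat G$.
\end{proposition}

\begin{proof}
Let $\cH=\Spf A/I$ be Zariski dense, so that a regular function on $G$ vanishing on $\cH$ is zero. The group $G$ acts on $A/\m^k$ by conjugation. The stabilizer of $(I+\m^k)/\m^k$ is a closed subscheme containing $\cH$, so it is all of $G$. Hence $G(T)$ normalizes $\cH(T)$ for every $T$.

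Put $\psi_g(x)=gxg^{-1}x^{-1}$. For $F\in I$, the function $(g,x)\mapsto F(\psi_g(x))$ on $G\times\Spec A/\m^k$ is an element of $\OO(G)\otimes A/\m^k$. By normality it vanishes when $g$ is restricted to $\cH$, so it is zero. Thus $\psi_g$ maps $\widehat G$ into $\cH$ for every $g\in G(K)$. The identity
$$\psi_g(x_0x)=(gx_0g^{-1})\,\psi_g(x)\,x_0^{-1}$$
now shows that $\psi_g$ maps the formal neighbourhood of any $x_0\in G(K)$ into $\psi_g(x_0)\cH$.

The images of the $\psi_g$ are irreducible, contain $1$, and generate $G$. By \cite{Borel}, Proposition 2.2, there is a surjective morphism of the form
$$\Psi\colon G^r\to G,\qquad\Psi(x_1,\dots,x_r)=\psi_{g_1}(x_1)^{\pm1}\cdots\psi_{g_r}(x_r)^{\pm1}.$$
By normality, $\Psi$ maps the formal neighbourhood of any $K$-point $x$ into $\Psi(x)\cH$. Choose $x$ at which $\Psi$ is flat. The induced map of completed local rings is then injective, so $I=0$.
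\end{proof}

\section{Mumford curves}\label{curves}

From now on $K$ is as in the introduction; such a field is uncountable. Analytic spaces are taken in the sense of Berkovich \cite{Berkovich}, and we use GAGA for projective schemes.

\subsection*{Schottky groups}
A \emph{Schottky group} is a finitely generated, free and discontinuous subgroup $\Gamma\subset\PGL(2,K)$. We always assume that its rank is at least two. We use the following facts from \cite{Mumford} and \cite{GvdP}. The limit set $\Lambda\subset\PP^1(K)$ is compact and infinite. Its complement $\Omega$ is connected, and $\Omega\to\Gamma\backslash\Omega$ is a topological covering. The quotient is the analytification of a smooth projective curve. A subgroup of finite index in $\Gamma$ is a Schottky group with the same limit set. Note also that $\Gamma$ is Zariski dense in $\PGL(2)$, since proper algebraic subgroups of $\PGL(2)$ are virtually solvable.

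In this section we consider one Schottky group $\Gamma$, and $\pi\colon\Omega\to X^{\an}$ denotes its uniformization. The following lemma is well known.

\begin{lemma}\label{liouville}
A bounded analytic function on $\Omega$ is constant.
\end{lemma}

\begin{proof}
We may assume that $\infty\in\Omega$ and that the function $u$ satisfies $|u|\leq1$. Cover $\Lambda$ by finitely many disjoint open discs of radius $\varepsilon\in|K^*|$, with centres $\lambda_s\in\Lambda$. On their complement, the Mittag-Leffler decomposition reads $u=u(\infty)+\sum_su_s$, with $|u_s(z)|\leq\varepsilon/|z-\lambda_s|$. By the ultrametric inequality, $|u(z)-u(\infty)|\leq\varepsilon/\operatorname{dist}(z,\Lambda)$. Now let $\varepsilon\to0$.
\end{proof}

\subsection*{Rigidity of equivariant maps}

\begin{proposition}\label{rigidity}
Let $C$ be a connected smooth projective curve, and let $\widetilde C\to C^{\an}$ be a connected Galois topological covering with group $\Delta$. Let $\rho\colon\Delta\to\Gamma$ be a homomorphism, and let $u_1\colon\widetilde C\to\Omega$ be a nonconstant $\rho$-equivariant analytic map. Then:
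\begin{enumerate}
\item[\textup{(a)}] $\rho(\Delta)$ has finite index in $\Gamma$;
\item[\textup{(b)}] every $\rho$-equivariant analytic map $u_2\colon\widetilde C\to\Omega$ equals $u_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
After dividing $\widetilde C$ by $\ker\rho$, we may assume that $\Delta\subseteq\Gamma$. The map $u_1$ induces a nonconstant morphism $C^{\an}\to\Delta\backslash\Omega$ of connected smooth curves without boundary. Its image is open and compact, so it is surjective. Hence $\Delta\backslash\Omega$ is compact, which proves (a). The induced morphism is then a nonconstant morphism of smooth projective curves, so it is finite and flat. The same holds for its base change $u_1$.

For (b), choose the coordinate so that $\infty\in\Omega$. For distinct $\lambda,\lambda'\in\Lambda$, the cross-ratio
$$r_{\lambda,\lambda'}=\frac{u_1-\lambda}{u_1-\lambda'}\cdot\frac{u_2-\lambda'}{u_2-\lambda}$$
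is an invertible analytic function on $\widetilde C$. We show that it is bounded.

Choose a compact set $\Phi\subseteq\widetilde C$ whose translates under $\Delta$ cover $\widetilde C$. The sets $u_1(\Phi)$ and $u_2(\Phi)$ are compact in $\Omega$. So there is $\varepsilon>0$ with $|u_s-\lambda|\geq\varepsilon$ on $\Phi$ for $s=1,2$ and all $\lambda\in\Lambda$. Since
$$\frac{u_s-\lambda}{u_s-\lambda'}=1+\frac{\lambda'-\lambda}{u_s-\lambda'},$$
all the functions $r_{\lambda,\lambda'}$ are bounded on $\Phi$ by $\max(1,\operatorname{diam}(\Lambda)/\varepsilon)^2$. By equivariance and the invariance of the cross-ratio,
$$r_{\lambda,\lambda'}\circ\delta=r_{\delta^{-1}\lambda,\,\delta^{-1}\lambda'}\qquad(\delta\in\Delta).$$
So the same bound holds on all of $\widetilde C$.

The coefficients of the characteristic polynomial of $r_{\lambda,\lambda'}$ with respect to the finite flat map $u_1$ are thus bounded analytic functions on $\Omega$. They are constant by Lemma \ref{liouville}. As $\widetilde C$ is connected and reduced, $r_{\lambda,\lambda'}$ is constant. This says that $u_2=b\circ u_1$ for a M\"obius transformation $b$ that fixes $\lambda$ and $\lambda'$. Since $u_1$ is nonconstant, $b$ does not depend on the pair $\lambda,\lambda'$. So $b$ fixes the infinite set $\Lambda$ pointwise, and $b=1$.
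\end{proof}

\subsection*{The bundle of jets}
Let $P$ be the variety of invertible $2$-jets from $\PP^1$ to $X$. It is quasi-projective of dimension four, and it has a source map $\tau\colon P\to\PP^1$ and a target map $x\colon P\to X$. The group $\PGL(2)$ acts on $P$ from the right, by precomposition. In every characteristic we have
$$\frac{\alpha z}{1+\beta z}=\alpha z-\alpha\beta z^2+\cdots,$$
so the stabilizer of $0$ in $\PGL(2)$ is isomorphic to the group of invertible $2$-jets at $0$. Hence $x\colon P\to X$ is a principal $\PGL(2)$-bundle.

Define
$$\varpi\colon\Omega\times\PGL(2)^{\an}\to P^{\an},\qquad\varpi(z,g)=\text{the $2$-jet of $\pi\circ g$ at $g^{-1}z$}.$$
This is a map of principal bundles over $\pi$. It identifies $P^{\an}$ with the quotient by the action $\gamma(z,g)=(\gamma z,\gamma g)$ of $\Gamma$, and it satisfies
\begin{equation}\label{source}
\tau(\varpi(z,g))=g^{-1}z.
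\end{equation}

\begin{lemma}\label{algebraic}
There is a cocycle $\phi$ on the algebraic variety $P$, with values in $\PGL(2)$, such that
\begin{equation}\label{MC}
\phi\bigl(\varpi(z,g),\varpi(z',g')\bigr)=g^{-1}g'
\end{equation}
whenever $(z,g)$ and $(z',g')$ are infinitesimally near.
\end{lemma}

\begin{proof}
The right hand side of \eqref{MC} is invariant under $\Gamma$, so it defines an analytic cocycle. It remains to see that this is algebraic. The rule $(z,g)\mapsto(z',g)$ defines an analytic isomorphism $\epsilon_k$ between the two pullbacks of $P$ to $X^{(k)}$. This is a section of the scheme of such isomorphisms, which is affine and of finite type over the projective scheme $X^{(k)}$. By GAGA, $\epsilon_k$ is algebraic. Finally, $\phi$ is determined by $\epsilon_k(w)\cdot\phi(w,w')=w'$.
\end{proof}

\section{Ax--Schanuel for Mumford curves}\label{proof}

We return to the notation of the introduction. Put $\Gamma=\prod\Gamma_i$ and $G=\PGL(2)^n$. Let $P=\prod P_i$ be the product of the bundles of jets of the $X_i$, with maps $\tau_i\colon P\to\PP^1$ and $x_i\colon P\to X_i$. Taking products, we obtain a covering $\varpi\colon\Omega\times G^{\an}\to P^{\an}$ and a cocycle $\phi$ on $P$ that satisfy \eqref{source} and \eqref{MC}.

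Frobenius twists enter through the following form of the lemma of Goursat and Ribet (compare \cite{Ribet}, \S5.2).

\begin{lemma}\label{goursat}
Let $N\subsetneq G$ be a connected smooth algebraic subgroup that maps onto each factor. Then there are $i\neq j$, $a\in\PGL(2,K)$ and $q$ such that $g_j=a\,g_i^{(q)}a^{-1}$ for all $g\in N$.
\end{lemma}

\begin{proof}
The group $\PGL(2,K)$ is simple and nonabelian. If $N(K)$ mapped onto every product of two factors, then taking iterated commutators would show that it contains every factor. So the image $N'$ of $N$ in some product of two factors is a proper subgroup. By Goursat's lemma, both projections of $N'$ are bijective on $K$-points. Hence $N'$ is semisimple of dimension three, and there is an isogeny $\SL(2)\to N'$.

By the classification of isogenies (\cite{Springer}, \S9.6), every isogeny $\SL(2)\to\PGL(2)$ has the form $s\mapsto b\,s^{(q)}b^{-1}$. Let $(b_1,q_1)$ and $(b_2,q_2)$ correspond to the two projections, ordered so that $q_1\leq q_2$. Then $q=q_2/q_1$ and $a=b_2(b_1^{(q)})^{-1}$ have the required property.
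\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}, part \textup{(i)}]
Let $z^0$ be the base point of $\cU$, and put $w_0=\varpi(z^0,1)$. The map $z\mapsto\varpi(z,1)$ identifies $\cU$ with a formal germ in $P$ at $w_0$. By \eqref{MC}, this germ lies in the leaf at $w_0$. Let $W\subseteq P$ be its Zariski closure. Since no $t_i$ is constant, the maps $\tau_i$ and $x_i$ are nonconstant on $W$.

Regard $f_i$ as a rational function on $X_i$, with $df_i\neq0$. To a jet $\sigma\in P_i$, assign its source $\tau_i$ and the first three Taylor coefficients of $f_i\circ\sigma$. This defines a quasi-finite map to affine $4$-space on the open set where $\tau_i\neq\infty$ and $x_i$ is neither a pole nor a critical point of $f_i$. The variety $W$ meets the product of these open sets. On $\cU$, the four functions are $t_i$, $f_i(t_i)$, $f_i'(t_i)$ and $f_i^{[2]}(t_i)$. So the transcendence degree in the theorem equals $\dim W$.

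Suppose that $\dim W<3n+\dim\cU$. Theorem \ref{formal} gives a formal subgroup $\cH$ of dimension less than $3n$ in which $\phi$ takes its values on the smooth locus of $W$. By Proposition \ref{sparse}, the Zariski closure $N$ of $\cH$ is a proper subgroup of $G$. We will deduce that a special relation holds on $\cU$.

Let $W'\subseteq W$ be the dense open set of smooth points $w$ with $x_i(w)\neq x_i(w_0)$ for all $i$. Take any $w\in W'(K)$. Choose an irreducible curve in $W$ through $w_0$ and $w$. Let $C^\circ\to W$ be its normalization, and let $c_0\in C^\circ$ lie over $w_0$. The map $C^\circ\to X$ extends to the smooth projective completion $C$ of $C^\circ$, and each of its components $C\to X_i$ is nonconstant.

Let $\widetilde C$ be the connected component of $C^{\an}\times_{X^{\an}}\Omega$ that contains $\tilde c_0=(c_0,z^0)$. Let $\Delta\subseteq\Gamma$ be its stabilizer, with image $\Delta_i$ in $\Gamma_i$, and let $z=(z_1,\dots,z_n)\colon\widetilde C\to\Omega$ be the projection. The part $\widetilde C^\circ$ lying over $C^\circ$ is the complement of a discrete set of $K$-points, so it is connected. There is a unique analytic map
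$$g=(g_1,\dots,g_n)\colon\widetilde C^\circ\to G^{\an}$$
such that $\varpi(z,g)$ is the given map to $W^{\an}$. It satisfies $g(\tilde c_0)=1$ and $g(\delta c)=\delta g(c)$ for $\delta\in\Delta$.

Let $\tilde c_1\in\widetilde C^\circ$ lie over $w$. Since $w$ is a smooth point of $W$, formula \eqref{MC} shows that $g$ maps the formal neighbourhood of $\tilde c_1$ into $g(\tilde c_1)N$. By the identity principle, $g$ maps all of $\widetilde C^\circ$ into this coset. The coset contains $g(\tilde c_0)=1$, and $\delta=g(\delta\tilde c_0)$ for $\delta\in\Delta$. Hence
\begin{equation}\label{inN}
g(\widetilde C^\circ)\subseteq N^{\an}\qquad\text{and}\qquad\Delta\subseteq N(K).
\end{equation}

By Proposition \ref{rigidity}(a), each $\Delta_i$ has finite index in $\Gamma_i$, so it is Zariski dense in $\PGL(2)$. Thus $N$ maps onto each factor of $G$. Fix $i,j,a,q$ as in Lemma \ref{goursat}. These data depend only on $N$, and not on $w$ or on the curve.

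By \eqref{inN}, we have $\delta_j=a\delta_i^{(q)}a^{-1}$ for all $\delta\in\Delta$. This has two consequences. First, $a\Gamma_i^{(q)}a^{-1}$ is commensurable with $\Gamma_j$. In particular, the bijection $\zeta\mapsto a\cdot\zeta^q$ carries $\Lambda_i$ onto $\Lambda_j$, and hence $\Omega_i$ onto $\Omega_j$. Second, the two maps
$$z_j,\ \ a\cdot z_i^{\,q}\ \colon\ \widetilde C\to\Omega_j$$
are equivariant for the same homomorphism $\Delta\to\Gamma_j$. By Proposition \ref{rigidity}(b) they are equal. Using \eqref{source} and \eqref{inN}, we find on $\widetilde C^\circ$ that
$$\tau_j=g_j^{-1}z_j=a\,(g_i^{(q)})^{-1}a^{-1}\cdot(a\cdot z_i^{\,q})=a\cdot(g_i^{-1}z_i)^q=a\cdot\tau_i^{\,q}.$$

In particular, the algebraic equation $\tau_j=a\cdot\tau_i^{\,q}$ holds at $w$. As $w\in W'(K)$ was arbitrary, it holds on $W$. On $\cU$ it becomes the special relation $t_j=a\cdot t_i^{\,q}$, contrary to the hypothesis. This proves the first inequality. The second follows by discarding $2n$ of the generators.
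\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}, part \textup{(ii)}]
Consider the indices $i$ for which $z_i$ is nonconstant on $Y$. Write $i\preceq j$ if $i=j$ or a special relation $z_j=a\cdot z_i^{\,q}$ holds on $Y$. Composing relations shows that $\preceq$ is transitive. Two indices with a common lower bound or a common upper bound are comparable. Indeed, for $q\leq q'$ we have on $Y$ the implications
\begin{align*}
z_j=a\cdot z_i^{\,q},\ \ z_k=b\cdot z_i^{\,q'}\quad&\Longrightarrow\quad z_k=b\,(a^{-1})^{(q'/q)}\cdot z_j^{\,q'/q},\\
z_i=a\cdot z_j^{\,q}=b\cdot z_k^{\,q'}\quad&\Longrightarrow\quad z_j=(a^{-1}b)^{(1/q)}\cdot z_k^{\,q'/q}.
\end{align*}
The resulting relations are special, because $g\mapsto g^{(q)}$ is an automorphism of the group $\PGL(2,K)$. So comparability is an equivalence relation, and each class has a least element. Let $S$ contain one such element from each class.

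Every $z_j$ with $j\notin S$ is then either constant on $Y$, with value in $\Omega_j(K)$, or given on $Y$ by a special relation $z_j=a_j\cdot z_{i(j)}^{\,q_j}$ with $i(j)\in S$. These equations define a weakly special $Z\supseteq Y$. Projection identifies $Z$ with $(\PP^1)^S$, and $Z\cap\Omega$ with $\prod_{i\in S}\Omega_i$.

For $i\in S$, choose a subgroup $\Gamma_i'\subseteq\Gamma_i$ of finite index such that $a_j(\Gamma_i')^{(q_j)}a_j^{-1}\subseteq\Gamma_j$ whenever $i(j)=i$. Then $\pi(Z\cap\Omega)$ is the image of a finite morphism
$$\prod_{i\in S}\Gamma_i'\backslash\Omega_i\longrightarrow X^{\an}.$$
By GAGA, it is an irreducible closed subvariety of dimension $|S|$.

We may assume that $S$ is nonempty. Regard $Y$ as a subvariety of $(\PP^1)^S$, and let $\cU$ be a formal branch of $Y$ at a $K$-point of $\prod_{i\in S}\Omega_i$. This germ has dimension $\dim Y$ and is Zariski dense in $Y$. By the choice of $S$, part (i) applies to it. Since the $t_i$ generate a field of transcendence degree $\dim Y$, the functions $f_i(t_i)$, $i\in S$, are algebraically independent. So the Zariski closure of $\pi(Y\cap\Omega)$ has dimension at least $|S|$, and it must equal $\pi(Z\cap\Omega)$.

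Finally, if $\pi(Y\cap\Omega)\subseteq V$, then also $\pi(Z\cap\Omega)\subseteq V$. If $Y$ is maximal with this property, then $Y=Z$.
\end{proof}

\begin{remark}
None of the exceptions in Theorem \ref{mainthm} can be omitted. Let $\cU$ be a germ of the hypersurface defined by one special relation, or by one equation $z_j=c_j$. The description of $\pi(Z\cap\Omega)$ above shows that the $t_i$ and $f_i(t_i)$ generate a field of transcendence degree at most $2n-2$, whereas $n+\dim\cU=2n-1$.
\end{remark}

\begin{remark}
In the example of the introduction, the arguments $z,\ z+z^p,\ z+z^{p^2},\dots$ are separable rational functions of pairwise different degrees. Separability excludes a special relation with $q>1$, and the degrees exclude one with $q=1$. Apply part (i) to finitely many of them, near a value of $z$ at which all of them lie in the domain of discontinuity. Such a value exists because the excluded set is compact. This gives the independence that was claimed, even with the second Hasse derivatives included.
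\end{remark}

\begin{remark}
Theorem \ref{formal} and Proposition \ref{sparse} make no use of the absolute value on $K$. They apply to any stratified principal bundle whose structure group $G$ is connected, affine and perfect. If a formal germ $\cU$ in a leaf has a Zariski closure $W$ of dimension less than $\dim\cU+\dim G$, then the pullback of the stratified bundle to the smooth locus of $W$ reduces to a proper algebraic subgroup of $G$. This is an analogue, in all characteristics, of the general theorem of \cite{BCFN}. For other uniformizations, what remains to be supplied is a description of the subvarieties on which such a reduction exists.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ax1} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) \textbf{93} (1971), 252--268.

\bibitem{Ax2} J.~Ax, \emph{Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups}, Amer. J. Math. \textbf{94} (1972), 1195--1204.

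\bibitem{Berkovich} V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag and J.~Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem{Borel} A.~Borel, \emph{Linear algebraic groups}, second ed., Grad. Texts in Math. 126, Springer, 1991.

\bibitem{CFN} G.~Casale, J.~Freitag and J.~Nagloo, \emph{Ax--Lindemann--Weierstrass with derivatives and the genus $0$ Fuchsian groups}, Ann. of Math. (2) \textbf{192} (2020), 721--765.

\bibitem{CLL} A.~Chambert-Loir and F.~Loeser, \emph{A nonarchimedean Ax--Lindemann theorem}, Algebra Number Theory \textbf{11} (2017), 1967--1999.

\bibitem{GvdP} L.~Gerritzen and M.~van der Put, \emph{Schottky groups and Mumford curves}, Lecture Notes in Math. 817, Springer, 1980.

\bibitem{Kowalski} P.~Kowalski, \emph{Ax--Schanuel condition in arbitrary characteristic}, J. Inst. Math. Jussieu \textbf{18} (2019), 1157--1213.

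\bibitem{Mumford} D.~Mumford, \emph{An analytic construction of degenerating curves over complete local rings}, Compositio Math. \textbf{24} (1972), 129--174.

\bibitem{Nagata} M.~Nagata, \emph{Local rings}, Interscience, 1962.

\bibitem{PT} J.~Pila and J.~Tsimerman, \emph{Ax--Schanuel for the $j$-function}, Duke Math. J. \textbf{165} (2016), 2587--2605.

\bibitem{Ribet} K.~A. Ribet, \emph{Galois action on division points of Abelian varieties with real multiplications}, Amer. J. Math. \textbf{98} (1976), 751--804.

\bibitem{Springer} T.~A. Springer, \emph{Linear algebraic groups}, second ed., Progr. Math. 9, Birkh\"auser, 1998.

\end{thebibliography}

\end{document}
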